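# Finite-time blow-up in Martin's reaction-diffusion system via a shadow limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** When one diffusing substance is converted into another at the rate $uh(v)$, mass is conserved and the consumed substance stays bounded. Martin's problem asks whether the solutions are then global in time. We show that they need not be. If the product diffuses slightly faster than the reactant, there is a smooth increasing $h$ for which a solution blows up in finite time. For all diffusion coefficients $d_1<d_2$ we obtain blow-up with a rate $uh(v-\theta u)$. In both cases $h(v)\le C\exp(v^\beta)$, where $\beta>d_2/(d_2-d_1)$ is arbitrary, so the known growth threshold for global existence is sharp. The solution is an accelerating flame whose reaction layer is governed by a shadow system. We control the error up to the blow-up time by truncation and by linearization at the time-dependent shadow solution.

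## 1. Introduction

The conversion of one substance into another is among the simplest processes described by a reaction-diffusion system. On a bounded domain $\Omega\subset\mathbb R^n$ it reads
$$
u_t-d_1\Delta u=-f(u,v),\qquad v_t-d_2\Delta v=f(u,v),\qquad \partial_{\mathbf n} u=\partial_{\mathbf n} v=0\ \text{ on }\partial\Omega, \tag{1.1}
$$
with bounded non-negative initial data. The rate $f\ge0$ is locally Lipschitz and $f(0,v)=0$. In combustion, $u$ is the fuel and $v$ the temperature. The maximum principle bounds $u$, and also $v$ if $d_1=d_2$. Whether $v$ stays bounded on finite time intervals for $d_1\ne d_2$ is a question going back to R. H. Martin, the model case being $f=uh(v)$; see the survey [14].

Global existence was proved for small powers of $v$ by Alikakos [1], for all powers by Masuda [12], and for polynomial growth in [7]. Subexponential rates are treated in [5], and exponential rates with little fuel in [2]. On the whole space, no growth condition is needed if $d_1\ge d_2$ [11]. Herrero, Lacey and Velázquez [6] proved global existence on the whole space for a class of rates containing $ue^v$. They also suggested, on the basis of a linear example, that other rates might cause blow-up. The strongest positive result known to us is the recent preprint [4]. On smooth convex domains and for $d_1<d_2$, it gives global bounded solutions for growth of type $\exp(v^\beta)$ with
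$$
\beta<\frac{d_2}{d_2-d_1}. \tag{1.2}
$$
The blow-up examples of Pierre and Schmitt [15] concern more general mass-dissipating systems and are not of the form (1.1). To our knowledge, no blow-up solution of (1.1) was known.

In this paper we construct such solutions. This answers Martin's question negatively and shows that the bound in (1.2) cannot be raised, for any $d_1<d_2$.

The error analysis resembles the work of Kowall, Marciniak-Czochra and Mikelić [8] on the long-time shadow limit, from which we take the shadow viewpoint and the use of truncation. They replace a fast diffusing quantity by a function of time, linearize at the resulting time-dependent solution, and truncate the nonlinearity. A condition on the linearized problem then gives $L^\infty$ bounds that are uniform in time and make the truncation inactive. In our setting the diffusion coefficients are fixed, but diffusion becomes infinitely fast on the scale of a thinning reaction layer. Flames with $d_1<d_2$ are expected to be unstable [17], so we use hyperbolicity where [8] has a stability condition. The layer profile is classical in combustion theory [10, 18]. The path of the flame lies on the scale of Petrovsky's criterion [13] and is produced by the method of images [9].

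Section 2 describes the approach and states the results. Section 3 constructs an approximate solution, and Section 4 contains the error estimates and the proof of blow-up. Hyperbolicity is verified in Section 5, and Section 6 gives examples. Facts on the linear layer equation are collected in the Appendix.

## 2. Main results

We take $\Omega=(-1,1)$, $0<d_1<d_2$ and $f=uh(v-\theta u)$ with $\theta\ge0$. Put
$$
\gamma=d_1/d_2,\qquad \kappa=\gamma^{-1/2}-1,\qquad \vartheta=\gamma/(\gamma+\theta)\in(0,1].
$$
Rescale time by $d_1$, set $U=u$ and $V=v/\gamma$, and rescale $h$. Then (1.1) becomes
$$
U_t-U_{xx}=-Uh(W-U),\qquad \gamma V_t-V_{xx}=Uh(W-U),\qquad W=\vartheta(U+V). \tag{2.1}
$$
Martin's model case is $\vartheta=1$.

### Main assumption and approach

Let $t=0$ be the blow-up time and $s=-\log|t|$. The reaction will take place near a front $x=-R|t|^{1/2}$ with $R^2\sim4p\log s$, where $1<p<1/\gamma$. Per unit of $s$, the origin loses fuel at a rate of about $s^{-p}$ and gains heat at a rate of about $s^{-\gamma p}$. Only the first rate is integrable. This is the mechanism of blow-up.

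The identity $W_{xx}=\vartheta(U+\gamma V)_t$ contains no reaction term. Across a thin layer, $W$ is therefore close to a function $\xi$ of time, and $U$ is close to a solution of the *shadow problem*
$$
U_{xx}=Uh(\xi-U). \tag{2.2}
$$
In the variables $(y,\tau)$ of the layer, its solution will be close to the function $P$ defined by
$$
P''=\tfrac12Pe^{-P},\qquad P(-\infty)=0,\qquad P(y)-y\to0\quad(y\to\infty).
$$
We have $(P')^2=\Gamma_0(P)$ with $\Gamma_0(q)=1-(1+q)e^{-q}$, and $P\asymp e^{y/\sqrt2}$ for $y\le0$. Set
$$
A=\tfrac12e^{-P},\quad F=AP=P'',\quad L=\partial_y^2-A,\quad w=e^{-|y|/2},\quad \langle y\rangle=(1+y^2)^{1/2}.
$$
Then $\langle y\rangle^2F\le Cw$.

Let $G_\gamma(x,t)=(4\pi\gamma t)^{-1/2}e^{-\gamma x^2/4t}\mathbf 1_{t>0}$ be the fundamental solution of $\gamma\partial_t-\partial_x^2$, and let $K=G_\gamma-\gamma^{-1/2}G_1$. This kernel satisfies
$$
0\le K\le C\min\{t^{-1/2},x^2t^{-3/2}\},\quad |K_x|\le C\min\{t^{-1},|x|t^{-3/2}\},\quad |K_{xx}|+|K_t|\le Ct^{-3/2}. \tag{2.3}
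$$
Suppose that the rate $h$ in the layer is multiplied by $1+\psi(y,\tau)$. To first order, the changes in the fuel, in the heat release and in $W$ are
$$
\phi_\psi(\tau)=-\int_0^\infty e^{\sigma L}\big(F\psi(\tau-\sigma)\big)\,d\sigma,\qquad \rho_\psi=A\phi_\psi+F\psi,\qquad W_\psi=\vartheta\,(K*\rho_\psi-\kappa\phi_\psi),
$$
where $*$ is convolution in space and time. The argument of $h$ changes by
$$
\mathcal T\psi=W_\psi-\phi_\psi .
$$
By Lemma A.2, $\mathcal T$ is bounded on $\mathcal X=\langle y\rangle^2L^\infty(\mathbb R^2)$. We also write $\mathcal B=\langle y\rangle^2L^\infty(\mathbb R)$.

**Assumption 1 (Hyperbolicity).** The equation $\mathcal T\psi=\psi$ has no solution $\psi=e^{i\omega\tau}\psi_0(y)$ with $\omega\in\mathbb R$ and $0\ne\psi_0\in\mathcal B$.

This assumption controls the fast part of the error. The slow part is absorbed into $\xi$, and $h$ is defined in terms of $\xi$. Thus $h$ is found together with the solution.

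### Blow-up under hyperbolicity

**Theorem 2.1.** *Let Assumption 1 hold and let $\beta>d_2/(d_2-d_1)$. Then there are $h\in C^\infty(\mathbb R)$ with*
$$
h>0,\qquad h'>0,\qquad h(z)\le C\exp(z^\beta)\quad(z\ge0),
$$
*and smooth non-negative initial data with the following property. The solution of (1.1) on $(-1,1)$ with $f=uh(v-\theta u)$ has a finite maximal existence time $T$, and $\|v(t)\|_{L^\infty}\to\infty$ as $t\to T$. The only blow-up point is $x=0$.*

### Blow-up without further assumptions

**Theorem 2.2.** *There is an absolute constant $\kappa_0>0$ such that the conclusion of Theorem 2.1 holds whenever*
$$
0<\sqrt{d_2/d_1}-1\le\kappa_0\,(1+\theta d_2/d_1). \tag{2.4}
$$
*In particular, it holds*

1. *for $f=uh(v)$, if $1<d_2/d_1\le(1+\kappa_0)^2$;*
2. *for all $d_1<d_2$, if $\theta=1/(4\kappa_0)$.*

Part 1 settles Martin's problem. In part 2 we have $f\le Cu\exp(v^\beta)$, which shows that the threshold in (1.2) is optimal. We do not decide the critical value of $\beta$, nor the behavior for a prescribed function such as $h(v)=e^{v^2}$.

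## 3. Preliminary results

Fix $p\in(1,1/\gamma)$ such that $\alpha=\gamma p$ satisfies $1/(1-\alpha)<\beta$. Fix $0<\varepsilon<\min\{1-\alpha,\alpha/2\}$ and set
$$
N=\log^2s,\qquad \eta=s^{-\alpha-\varepsilon}.
$$
Functions of $t<0$ are also regarded as functions of $s$, and a prime on them means $d/ds$.

We write $\tilde O(q)$ for a quantity bounded by $CN^C|q|$, and $O(s^{-\infty})$ for one bounded by $C_ks^{-k}$ for every $k$. In particular $e^{-cN}=O(s^{-\infty})$. The symbol $o(1)$ refers to $s\to\infty$. Unless stated otherwise, all constants and rates depend only on $\gamma,\vartheta,p,\varepsilon$.

We use two smooth cut-offs with values in $[0,1]$. The function $\chi$ equals $1$ on $[-\frac12,\frac12]$ and has support in $(-1,1)$. The function $\chi_+$ equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

### 3.1. Flame sheet

With $n(\sigma)=\langle\sigma\rangle^{-p}$, define
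$$
\bar U(x,t)=1+\int_0^\infty\big(1-e^{-kx+k^2t}\big)\,n(2\log k)\,\frac{dk}{k}.
$$
This function solves the heat equation, is increasing in $x$ and bounded above, and $\bar U(0,t)\to1$ as $t\to0$. It has a unique zero $X(t)=-R|t|^{1/2}<0$. Write $m=\bar U_x(X,t)=M|t|^{-1/2}$. Then
$$
(\partial_x^2-\partial_t)\bar U_+=m\,\delta_{X(t)}.
$$
We further set
$$
Z=\frac{\sqrt{4\pi\gamma}\,e^{\gamma R^2/4}}{\vartheta M},\qquad \ell=\frac1{mZ},\qquad \nu=Z\eta .
$$

**Lemma 3.1.** *For large $s$ we have $R^2=4p\log s+O(\log\log s)$, and both $M^{\pm1}$ and $(s^{-\alpha}Z)^{\pm1}$ are $\tilde O(1)$. Each derivative of positive order of $R$, $M$ and $\log Z$ is $\tilde O(1/s)$. Moreover, $\bar U_t=\bar U_{xx}=\tilde O(1/|t|)$ for $|x-X|\le|t|^{1/2}/N$.*

*Proof.* We have $\bar U(-\varrho|t|^{1/2},t)=\bar U(0,t)-J(\varrho,s)$, where
$$
J(\varrho,s)=\int_0^\infty(e^{k\varrho}-1)\,e^{-k^2}\,n(s+2\log k)\,\frac{dk}k .
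$$
Peetre's inequality gives $|n^{(j)}(s+a)|\le Cs^{-p-j}\langle a\rangle^{p+j}$ and $n(s+a)\ge cs^{-p}\langle a\rangle^{-p}$. Hence, for $\varrho\ge2$,
$$
|\partial_\varrho^i\partial_s^jJ|\le C\varrho^Cs^{-p-j}e^{\varrho^2/4},\qquad \min\{J,J_\varrho\}\ge c\varrho^{-C}s^{-p}e^{\varrho^2/4}.
$$
The lower bound comes from $k\in[\varrho/2,\varrho/2+1]$. In the same way, all $s$-derivatives of $\bar U(0,t)$ are $O(s^{-p})$. The claims follow from $J(R,s)=\bar U(0,t)\in[1,C]$, from $M=J_\varrho(R,s)$ and from implicit differentiation. ∎

By the choice of $\varepsilon$,
$$
\tilde O(\nu)=o(1),\qquad \tilde O(1/Z)=o(\nu),\qquad \tilde O(s^{-1}+Z^{-3/2})=o(\eta). \tag{3.1}
$$

Let $s_*$ be a large number, to be fixed in Section 4.3, with corresponding time $t_*$, and let $s_0=4s_*$. The layer variables and the layer are
$$
y=\frac{x-X}{\ell},\qquad \tau=\int_{t_*}^t\ell^{-2}\,dt',\qquad \Sigma=\{|y|\le N\}.
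$$
We have $|X_t|\le N|t|^{-1/2}$ and
$$
\ell^2\partial_t=\partial_\tau-a\,\partial_y,\qquad \partial_\tau=(MZ)^{-2}\partial_s,\qquad a=\ell X_t+\ell\ell_ty=\tilde O(1/Z)\quad(|y|\le2N). \tag{3.2}
$$

### 3.2. Shadow problem

Let $\xi_0(s)=\int_{s_*/2}^sZ^{-1}ds'$. We call $\xi\in W^{4,\infty}_{\rm loc}([s_*/2,\infty))$ *admissible* if
$$
\xi=\xi_0\quad(s\le s_0),\qquad |(\xi-\xi_0)^{(k)}|\le\eta N^{6k}\quad(1\le k\le4).
$$
Then $Z\xi'=1+\tilde O(\nu)$, so $\xi$ is increasing and $\xi(s)=s^{1-\alpha+o(1)}$ as $s\to\infty$.

A solution of (2.2) that vanishes at $-\infty$ and has slope $m$ at $+\infty$ must satisfy $m^2/2=\int_0^\infty q\,h(\xi-q)\,dq$. This motivates the definition
$$
H(\xi(s))=\tfrac12m^2=\tfrac12M^2e^s,\qquad h=H''\quad\text{on }[0,\infty).
$$

**Lemma 3.2.** *For $s\ge s_*$, $|q|\le2N$ and $0\le j\le3$,*
$$
H^{(j)}(\xi-q/Z)=\tfrac12m^2Z^je^{-q}\big(1+\tilde O(\nu)\big). \tag{3.3}
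$$
*For $q=0$ this holds for all $s\ge s_*/2$.*

*Proof.* For $q=0$, apply $(\xi')^{-1}d/ds$ to $\frac12M^2e^s$ a total of $j$ times. Use that $Z\xi'-1$, $M'/M$, $Z'/Z$ and their first two derivatives are $\tilde O(\nu)$. For general $q$, note that $\xi(s)-q/Z=\xi(s-q+\tilde O(\nu))$. ∎

Thus $h,h'>0$ on $[0,\infty)$. Near $0$ the function $h$ is smooth and independent of $\xi$. We fix one smooth extension to $(-\infty,0]$ with $h,h'>0$. For large $s$,
$$
h(\xi(s))\le s^2e^s. \tag{3.4}
$$

For $0\le q\le N$ put
$$
\Gamma(q,s)=2\ell^2\int_0^qq'h(\xi-q'/Z)\,dq'=1-\frac{H(\xi-q/Z)+(q/Z)H'(\xi-q/Z)}{H(\xi)} .
$$
Define $P_\xi(y,s)$ for $y\le N$ by $N-y=\int_{P_\xi}^N\Gamma^{-1/2}dq$, and let $A_\xi=\ell^2h(\xi-P_\xi/Z)$. Then $\partial_y^2P_\xi=A_\xi P_\xi$. In other words, $P_\xi/Z$ solves (2.2).

**Lemma 3.3.** *On $\Sigma$ we have $P_\xi=P(1+\tilde O(\nu))$ and $A_\xi=A(1+\tilde O(\nu))$. The function $\mathsf e=P_\xi-y\chi_+(y)$ satisfies $|\mathsf e|+|\mathsf e_y|+|\mathsf e_s|\le Cw$.*

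*Proof.* Apply (3.3) to the two expressions for $\Gamma$. This gives
$$
\Gamma=\Gamma_0\,(1+\tilde O(\nu)),\qquad 0\le1-\Gamma\le C(1+q)e^{-q},\qquad |\Gamma_s|\le C\min\{\Gamma,(1+q)e^{-q}\}.
$$
Hence $P_\xi(y)=P(y+\tilde O(\nu))$. The first two claims follow because $P'$ and $P'/P$ are bounded. The bounds for $\mathsf e$ follow from $\partial_yP_\xi=\Gamma(P_\xi)^{1/2}$ and
$$
P_\xi-y=\int_{P_\xi}^N(\Gamma^{-1/2}-1)\,dq,\qquad
\partial_sP_\xi=\Gamma(P_\xi)^{1/2}\Big[N'\big(\Gamma(N)^{-1/2}-1\big)-\frac12\int_{P_\xi}^N\frac{\Gamma_s}{\Gamma^{3/2}}\,dq\Big].\qquad∎
$$

### 3.3. Approximate solution

We join the flame sheet and the shadow solution by setting
$$
U_0=\chi_+(y)\,\chi(x)\,\bar U+Z^{-1}\chi(y/N)\,\mathsf e .
$$
This function is non-negative and bounded. It vanishes to the left of $\Sigma$ and near $x=1$.

**Lemma 3.4.** *On $\Sigma$ we have $ZU_0=P_\xi+\tilde O(1/Z)$. On $\Omega$,*
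$$
U_{0,xx}-U_{0,t}=\mathbf 1_\Sigma\,\ell^{-2}\big(A_\xi U_0+\tilde O(Z^{-2})\,w\big)+O(s^{-\infty})/|t|. \tag{3.5}
$$
*For $|x|\le\frac12$, the function $E=U_0-\bar U_+$ is supported in $\Sigma$, and $E=O(1/Z)$, $E_t=\tilde O(1/|t|)$.*

*Proof.* By Lemma 3.1, $Z\bar U-y$ and its $y$-derivative are $\tilde O(1/Z)$ on $\Sigma$. This gives the first claim.

Apply $Z\ell^2(\partial_x^2-\partial_t)$ to $U_0$ and use (3.2). The first summand of $U_0$ contributes $(y\chi_+)''+\tilde O(1/Z)\mathbf 1_{[0,1]}(y)$. The second contributes $\mathsf e_{yy}+\tilde O(1/Z)w$. The cut-off $\chi(y/N)$ acts only where $w=O(s^{-\infty})$. The cut-off $\chi(x)$ adds a bounded term to the left side of (3.5), and $1=O(s^{-\infty})/|t|$. Finally, $A_\xi(ZU_0-P_\xi)=\tilde O(1/Z)w+O(s^{-\infty})$, and (3.5) follows.

The bounds for $E$ follow from $y_t=\tilde O(Z/|t|)$ and Lemmas 3.1 and 3.3. ∎

## 4. Blow-up results

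### 4.1. Truncated problem

We prescribe the reaction rate inside the layer and cut off the reaction outside it. Let $\mathcal K$ be the set of triples $(\xi,\psi,g)$ such that

- $\xi$ is admissible;
- $\psi\in\mathcal X$ is real and $|\psi|\le\langle y\rangle^2$;
- $g$ is measurable on $\Omega\times[t_*,0)$, vanishes on $\Sigma$, and $0\le g\le\bar g:=s^{-10}/|t|$.

Put $c=\mathbf 1_\Sigma\,\ell^{-2}A_\xi(1+\nu\psi)\ge0$. With zero-flux boundary conditions, solve the linear problem
$$
U_t-U_{xx}=-cU-g,\qquad \gamma V_t-V_{xx}=cU+g,\qquad U(t_*)=\Lambda U_0(t_*),\quad V(t_*)=0. \tag{4.1}
$$
The constant $\Lambda$ will be determined by the condition $\lim_{t\to0}U(0,t)=1$.

By Lemmas 3.3 and 3.4, the error $\phi=U-U_0$ solves
$$
\phi_t-\phi_{xx}+c\phi=r-g,\qquad r=-\mathbf 1_\Sigma\,\eta\ell^{-2}\big(F\psi+o(1)w\big)+O(s^{-\infty})/|t|. \tag{4.2}
$$
We write $\rho=\phi_{xx}-\phi_t=c\phi-r+g$. Outside $\Sigma$ we have $|\rho|\le C\bar g$.

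### 4.2. Error estimates

The estimates of this subsection are uniform in $\mathcal K$ and in all large $s_*$. The function $b(y)$ is the barrier of Lemma A.1.

**Proposition 4.1.** *Exactly one $\Lambda$ gives $\lim_{t\to0}U(0,t)=1$, and $\Lambda=1+O(\eta(s_*))$. For this $\Lambda$, the function $U$ is bounded, and for $s\ge2s_*$ and $|x|\le|t|^{3/8}$,*
$$
-C\eta\,b(y)-Cs^{-9}\le\phi\le C\eta\,b(y)+O(s^{-\infty}). \tag{4.3}
$$
*For $s\ge3s_*$,*
$$
\sup_{|y|\le N}\frac{|\phi/\eta-\phi_\psi|}{\langle y\rangle^2}+\int_{|y|\le N}\langle y\rangle^2\,\big|\ell^2\rho/\eta-\rho_\psi\big|\,dy=o(1). \tag{4.4}
$$

*Proof. Step 1: a barrier.* For $\pm y\ge0$ let $\tilde b=\chi(y/2N)\,b(y)+(1-\chi(y/2N))\,b(\pm\infty)$. Since $\ell^2c=A(1+o(1))$ on $\Sigma$, Lemma A.1 and (3.2) give
$$
\tilde b_t-\tilde b_{xx}+c\tilde b\ge\tfrac12\mathbf 1_\Sigma\,\ell^{-2}w-O(s^{-\infty})/|t|. \tag{4.5}
$$
For $\Lambda=1$, comparison with $\pm C\big(\eta(s_*)\tilde b+\int_{s_*}^s\sigma^{-10}d\sigma\big)$ yields $|\phi|\le C\eta(s_*)$.

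*Step 2: the value at $x=0$.* Let $\phi$ solve (4.2) with $|\phi|\le C$. Let $\mathcal M(s)$ be the supremum of $|\phi(x,t')|$ over $s'\ge s$ and $|x|\le|t'|^{3/8}$. We claim that for $s\ge2s_*$ and $t\le\hat t<0$,
$$
|\phi(0,t)-\phi(0,\hat t)|\le Cs^{-(p-1)/2}\mathcal M(s/2)+Cs^{-9}. \tag{4.6}
$$
The cut-off $\zeta=\chi(x)\,\chi_+\big((x-X)|t|^{-1/2}-1\big)$ vanishes on $\Sigma$. Let $t_1=-|t|^{1/2}$, which corresponds to $s/2$. With $G=G_1(x,\hat t-t')$,
$$
\phi(0,\hat t)=\int G\zeta\phi\,dx\Big|_{t'=t_1}+\int_{t_1}^{\hat t}\!\!\int\Big[\phi\big(G(\zeta_t+\zeta_{xx})+2G_x\zeta_x\big)-G\zeta\rho\Big]dx\,dt' .
$$
The first term changes by $O(e^{-s/2})$ as $\hat t$ ranges over $[t,0)$. The term with $\rho$ and the terms with derivatives of $\chi(x)$ are $O(s^{-9})$.

The remaining terms are supported on an interval of length $|t'|^{1/2}$ on which $|x|\ge(R-2)|t'|^{1/2}$. There $|t'|^{1/2}G+|t'||G_x|\le(s')^{-p+o(1)}$. These terms are therefore bounded by $\mathcal M(s/2)\int_{s/2}^\infty(s')^{-p+o(1)}ds'$. This proves (4.6).

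*Step 3: normalization and decay.* By Steps 1 and 2, the solution with $\Lambda=1$ has a limit $1+O(\eta(s_*))$ at $x=0$. The same holds for the solution with $\Lambda=1$ and $g=0$, which is the derivative of the affine map $\Lambda\mapsto U$. This determines $\Lambda$ and gives $|\phi|\le C\eta(s_*)$ and $\phi(0,t)\to0$.

Let $\mathcal M_0(s)=\sup_{s'\ge s}|\phi(0,t')|$. Fix $t$ with $s\ge2s_*$, and let $t_1$ be as above. On each of the intervals $(-1,0)$ and $(0,1)$, compare $\phi(x,t')$ for $t'>t_1$ with
$$
\pm\Big[C\big(\eta(s)+\mathcal M_0(s/2)\big)\tilde b+C\operatorname{erf}\Big(\frac{|x|}{2\sqrt{t'-t_1}}\Big)+C\int_{s/2}^{s'}\sigma^{-10}d\sigma\Big].
$$
Since $g\ge0$, the last integrand can be replaced by $C_k\sigma^{-k}$ in the upper bound, for any $k$. At $t'=t$ and $|x|\le|t|^{3/8}$ the error function is $O(|t|^{1/8})$. Thus (4.3) holds with $\eta+\mathcal M_0(s/2)$ in place of $\eta$.

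Inserting this into (4.6) and letting $\hat t\to0$, we get
$$
\mathcal M_0(s)\le Cs^{-(p-1)/2}\big(\eta(s)+\mathcal M_0(s/4)\big)+Cs^{-9}\qquad(s\ge4s_*).
$$
We have $\eta(s/4)\le4\eta(s)$, and $\mathcal M_0\le C\eta$ on $[s_*,4s_*]$. For large $s_*$, induction over the intervals $[4^js_*,4^{j+1}s_*]$ gives $\mathcal M_0\le C\eta$ throughout. This proves (4.3).

*Step 4: the limit in the layer.* Take any sequence of data and of times with $s\to\infty$, and shift these times to $\tau=0$. By (3.2) and (4.2), $\phi/\eta$ solves a parabolic equation whose coefficients converge locally uniformly to those of $\partial_\tau-L$. Its right side is $-F\psi+o(1)$. The function $\phi_\psi$ solves $(\partial_\tau-L)\phi_\psi=-F\psi$.

By (4.3) and interior estimates, a subsequence of $\phi/\eta-\phi_\psi$ converges locally uniformly to a solution $z$ of $z_\tau=Lz$ on $\mathbb R^2$ with $|z|\le Cb$. Then $|z|\le Ce^{\sigma L}b$ for every $\sigma>0$, so $z=0$ by Lemma A.1.

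Hence $\phi/\eta-\phi_\psi\to0$ locally uniformly in $y$. On $\Sigma$ we have $\ell^2\rho/\eta=A\phi/\eta+F\psi+o(1)w+O(s^{-8})$. Now (4.4) follows from the bound (4.3) and $Ab\le Cw$. ∎

The next result is the shadow estimate. Up to the explicit corrector $W_\psi$, the function $W=\vartheta(U+V)$ is constant across the layer and grows like $\xi_0$.

**Proposition 4.2.** *For $s_1\ge s_0$ let $\mathcal W=\Sigma\cap\{|s-s_1|\le N(s_1)^{-6}\}$. There is a number $C_1$, depending on $s_1$ and on the data, such that*
$$
W=C_1+\xi_0+\eta\big(W_\psi+o(1)\langle y\rangle^2\big)\qquad\text{on }\mathcal W .
$$

*Proof.* An index $1$ denotes values at $s_1$, and we write $N$ for $N_1$. Let $d^2=e^N|t_1|$ and
$$
Q=\{|x|<d/2,\ -d^2/2<t<t_1/e\}.
$$
For $-d^2<t<t_1/e$, the quantities $R-R_1$, $M-M_1$, $Z/Z_1-1$ and $\eta/\eta_1-1$ are $\tilde O(1/s)$. At these times $|\phi|\le C\eta$ for $|x|\le d$, by (4.3).

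Since $|cU+g|\le Cs^2/|t|$, we have $V=O(s^3)$. In $Q$ we have $U=\bar U_++E+\phi$, and therefore
$$
(\gamma\partial_t-\partial_x^2)V=m\delta_X+(E_{xx}-E_t)+\rho .
$$
We construct functions $V^{(1)},V^{(2)},V^{(3)}$ that are $O(s^3)$ in $Q$ and have these three terms as their sources. Their sum differs from $V$ by a solution of the homogeneous equation. By interior gradient estimates, that solution is constant on $\mathcal W$ up to $\tilde O(s^3e^{-N/2})=O(s^{-\infty})$.

*Step 1: the sheet.* Define $\mathcal V$ by $\mathcal V(0)=0$ and
$$
\mathcal V'(z)=e^{\gamma z^2/4}\Big(\frac{\gamma}{\vartheta Z_1}\int_{-\infty}^ze^{-\gamma q^2/4}dq-M_1e^{-\gamma R_1^2/4}\,\mathbf 1_{z>-R_1}\Big).
$$
By the definition of $Z$, the bracket tends to $0$ at both ends of the line. Hence $\mathcal V'=\tilde O(\langle z\rangle^{-1})$, and the left derivative of $\mathcal V$ at $-R_1$ is $O(1/Z)$.

Direct differentiation shows that $V^\flat=s/(\vartheta Z_1)+\mathcal V(x|t|^{-1/2})$ has the source $m^\flat\delta_{X^\flat}$, where $m^\flat=M_1|t|^{-1/2}$ and $X^\flat=-R_1|t|^{1/2}$. Put
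$$
V^{(1)}=V^\flat+G_\gamma*\big[\mathbf 1_{t>-d^2}\,(m\delta_X-m^\flat\delta_{X^\flat})\big].
$$
With $\sigma=t-t'$ and some $\varsigma=\tilde O(1/s)$, the convolution is bounded by
$$
\tilde O(1)\int_{-d^2}^t|t'|^{-1/2}\Big(\varsigma\sigma^{-1/2}+\min\{\sigma^{-1/2},\,\varsigma|t'|^{1/2}\sigma^{-1}\}\Big)dt'=\tilde O(1/s).
$$
On $\mathcal W$ the point $z=x|t|^{-1/2}$ satisfies $z+R_1=\tilde O(1/Z)$. One-sided Taylor expansions give
$$
\mathcal V(z)=\mathcal V(-R_1)-M_1(z+R_1)_++\tilde O(Z^{-2}),\qquad \bar U_+=M_1(z+R_1)_++\tilde O(s^{-1}+Z^{-2}).
$$
By (3.1),
$$
\bar U_++V^{(1)}=\text{const}+\xi_0/\vartheta+o(\eta)\qquad\text{on }\mathcal W. \tag{4.7}
$$

*Step 2: the layer profile.* Extend $E$ by zero outside $\Sigma$ and put
$$
V^{(2)}=-E-(1-\gamma)\,\partial_t\big[G_\gamma*(\mathbf 1_{t>-d^2}E)\big].
$$
Lemma 3.4 gives $\|E(t)\|_{L^1}=\tilde O(|t|^{1/2}Z^{-2})$ and $\|E_t(t)\|_{L^1}=\tilde O(|t|^{-1/2}Z^{-1})$. For time lags $\sigma\le|t|/Z$ let the derivative act on $E$ and use $G_\gamma\le C\sigma^{-1/2}$. For larger lags use $|\partial_tG_\gamma|\le C\sigma^{-3/2}$. Both parts, and the boundary term at $\sigma=|t|/Z$, are $\tilde O(Z^{-3/2})$. Thus
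$$
E+V^{(2)}=o(\eta)\qquad\text{in }Q. \tag{4.8}
$$

*Step 3: the error.* Let $\tilde\phi=\chi(x/d)\chi(t/d^2)\phi$ and $\tilde\rho=\tilde\phi_{xx}-\tilde\phi_t$. Then $\tilde\phi=-G_1*\tilde\rho$. The function $V^{(3)}=G_\gamma*\tilde\rho$ is $O(s^3)$, and in $Q$,
$$
\phi+V^{(3)}=K*\tilde\rho-\kappa\phi . \tag{4.9}
$$
Let $\sigma_1=N^4\ell_1^2$ and $\sigma_2=N^{-4}|t_1|$. Split $K=k_1+k_2+k_3$ according to the time lag $\sigma$:
$$
k_1=K\chi(\sigma/\sigma_1),\qquad k_3=K\big(1-\chi(\sigma/\sigma_2)\big).
$$
At points of $\mathcal W$, the part of $\tilde\rho$ outside $\Sigma$ contributes $O(s^{-9})$ to the convolutions with $k_1$ and $k_2$. Indeed, $|\rho|\le C\bar g$ there, and the terms produced by the cut-off lie at distance at least $d/4$.

*Long lags.* We have $k_3*\tilde\rho=k*\tilde\phi$ with $k=(\partial_x^2-\partial_t)k_3$. By scaling, $\|k_x\|_{L^1}\le C\sigma_2^{-1/2}$ and $\|k_t\|_{L^1}\le C\sigma_2^{-1}$. The set $\mathcal W$ has extent $O(N^{-5}|t_1|^{1/2})$ in $x$ and $O(N^{-6}|t_1|)$ in $t$. Hence $k_3*\tilde\rho$ is constant on $\mathcal W$ up to $O(\eta N^{-2})$.

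*Intermediate lags.* Let $(x,t)\in\mathcal W$ and $\sigma\le\sigma_2$. At time $t-\sigma$ the layer lies within distance $D(\sigma)/2$ of $x$, where $D(\sigma)=10N(\ell_1+\sigma|t_1|^{-1/2})$. We may therefore replace $k_2(z,\sigma)$ by $k_2\chi(z/D)$. By (2.3),
$$
\big|(\partial_z^2-\partial_\sigma)\big(k_2\chi(z/D)\big)\big|\le C\sigma^{-3/2}\,\mathbf 1_{|z|\le D}.
$$
Integration by parts now gives
$$
|k_2*\tilde\rho|\le C\eta\int_{\sigma_1/2}^{\sigma_2}D(\sigma)\,\sigma^{-3/2}d\sigma+O(s^{-9})\le C\eta/N .
$$

*Short lags.* For $(x',t')\in\Sigma$ and $0<t-t'\le\sigma_1$, the ratios $\ell(t')/\ell(t)$ and $\eta(t')/\eta(t)$ are $1+\tilde O(Z^{-2})$. Moreover,
$$
x-x'=\ell\big(y-y'+\tilde O(1/Z)(\tau-\tau')\big),\qquad t-t'=\ell^2(\tau-\tau')\big(1+\tilde O(Z^{-2})\big).
$$
Since $K(\ell z,\ell^2\sigma)=\ell^{-1}K(z,\sigma)$, the bounds (2.3) allow us to compute the convolution in layer variables, with an error $\tilde O(\eta/Z)$. Also by (2.3),
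$$
K(y-y',\sigma)\le C\langle y\rangle^2\langle y'\rangle^2\min\{\sigma^{-1/2},\sigma^{-3/2}\}. \tag{4.10}
$$
Together with (4.4) and $|\rho_\psi|\le Cw$, this yields $k_1*\tilde\rho=\eta\big(K*\rho_\psi+o(1)\langle y\rang^2\big)$.

Finally, $\phi=\eta(\phi_\psi+o(1)\langle y\rangle^2)$ by (4.4). Adding (4.7), (4.8) and (4.9) and multiplying by $\vartheta$ proves the claim. ∎

### 4.3. Removal of the truncation

*Proof of Theorem 2.1. Step 1: a map of $\mathcal K$ into itself.* Given $(\xi,\psi,g)\in\mathcal K$, set
$$
\Xi(s)=W(X,t)-\xi_0(s)-\eta\,W_\psi(0,\tau).
$$
Take $j\in C_c^\infty(-1,1)$ with integral $1$. For $s\ge s_0$ and $N=N(s)$, let
$$
\bar\Xi(s)=\int\Xi(s')\,N^6j\big(N^6(s'-s)\big)\,ds' .
$$
By Proposition 4.2, the oscillation of $\Xi$ over the range of integration is $o(\eta)$. Hence $\bar\Xi$ is smooth, $\bar\Xi^{(k)}=o(\eta)N^{6k}$ for $1\le k\le4$, and
$$
W=\xi_0+\bar\Xi+\eta\big(W_\psi+o(1)\langle y\rangle^2\big)\qquad\text{on }\Sigma_0:=\Sigma\cap\{s\ge s_0\}. \tag{4.11}
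$$
Define $\hat\xi=\xi_0$ for $s\le s_0$, and
$$
\hat\xi=\xi_0+\int_{s_0}^s\chi_+(s'-s_0)\,\bar\Xi'(s')\,ds'\qquad(s\ge s_0).
$$
For $s\ge s_0+1$ we then have $\hat\xi=\xi_0+\bar\Xi-W_*$ with a constant $W_*$.

On $\Sigma_0$ put
$$
\Theta=Z\,(W-U-\xi_0-\bar\Xi)+P_\xi,\qquad
\mathcal N=\frac1\nu\left(\frac{h\big(\xi+(\Theta-P_\xi)/Z\big)}{h(\xi-P_\xi/Z)}-1\right).
$$
By (4.11), (4.4) and Lemma 3.4, $\Theta=\nu(\mathcal T\psi+o(1)\langle y\rangle^2)$. By Lemma 3.2, $h'/h=Z(1+\tilde O(\nu))$ at the arguments concerned. Therefore
$$
\mathcal N=\mathcal T\psi+o(1)\langle y\rangle^2 .
$$
Under Assumption 1, the operator $I-\mathcal T$ is invertible on $\mathcal X$ (Proposition 5.1). Define
$$
\hat\psi=(I-\mathcal T)^{-1}\big[\mathbf 1_{\Sigma_0}(\mathcal N-\mathcal T\psi)\big],\qquad
\hat g=\mathbf 1_{\Sigma^c}\min\{U_+\,h(W-U-W_*),\ \bar g\}.
$$
We now fix $s_*$ so large that $(\hat\xi,\hat\psi,\hat g)\in\mathcal K$ for all data in $\mathcal K$.

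*Step 2: a fixed point.* Give $\mathcal K$ the topology of $C^3_{\rm loc}$ for $\xi$, and the weak-* topology of $L^\infty$ for $\psi/\langle y\rangle^2$ and $g/\bar g$. It is convex, compact and metrizable.

Consider a convergent sequence of data. The functions $h$ converge in $C^1_{\rm loc}$, and the coefficients $c$ converge weak-* on compact time intervals. By parabolic compactness and uniqueness, the solutions of (4.1) with fixed $\Lambda$ converge locally uniformly. The limits that determine $\Lambda$ are attained uniformly, by (4.6), so $\Lambda$ converges too. The functions $W_\psi$ and $\mathcal T\psi$ are given by integrable kernels and converge pointwise.

It follows that $\hat\xi$, $W_*$, $\mathcal N$ and $\hat g$ converge. So does $\hat\psi$, since every weak-* limit point solves the same uniquely solvable equation. The Schauder–Tychonoff theorem now provides a fixed point.

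At the fixed point, $\xi$ is smooth, and hence so is $h$. The function $g$ is a locally bounded non-negative multiple of $U$, so $U\ge0$ and $V\ge0$. On $\Sigma_0$ we have $\psi=\mathcal N$. For $s\ge s_0+1$ this means
$$
c=h(W-U-W_*)\qquad\text{on }\Sigma .
$$

*Step 3: the truncation is inactive for large $s$.* From now on constants may depend on the solution. Let $Y=\vartheta V-W_*$, so that $W-U-W_*\le Y$. By (4.11), $Y=\xi-\vartheta P/Z+o(1/Z)$ on $\Sigma$. Outside $\Sigma$ we have $\gamma Y_t-Y_{xx}\le\bar g$.

Starting at a late time and taking $C$ large, compare $Y$ to the left and to the right of $\Sigma$ with the supersolutions
$$
\max\Big\{\xi(s+1),\,C-\frac{s^{-9}}{9\gamma}\Big\}\qquad\text{and}\qquad\max\Big\{\xi(s-\vartheta N/2),\,C-\frac{s^{-9}}{9\gamma}\Big\},
$$
respectively. Since $\xi\to\infty$, we obtain for large $s$
$$
Y\le\xi(s+1)\ \text{ on }\Omega,\qquad Y\le\xi(s-\vartheta N/2)\ \text{ for }y>N .
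$$

Next let $|x|\ge|t|^{3/8}$ and $t\le\hat t<0$. Apply Duhamel's formula from the time $t'=-|t|^{4/5}$. The source $g$ contributes $O(s^{-9})$. The source $cU$ has bounded total mass and lies at distance at least $|t|^{3/8}/2$ from $x$. By the Gaussian bound for the heat kernel, it contributes $O(s^{-\infty})$. Thus
$$
Y(x,\hat t)\le\xi(4s/5+2). \tag{4.12}
$$

Using (3.4), we now estimate $Uh(Y)$ outside $\Sigma$.

- For $y>N$, it is at most $Cs^2e^{s-\vartheta N/2}$.
- For $y<-N$ and $|x|\le|t|^{3/8}$, estimate (4.3) gives $U=\phi\le O(s^{-\infty})$, so it is $O(s^{-\infty})e^s$.
- For $|x|\ge|t|^{3/8}$, it is at most $Cs^2e^{4s/5}$.

In each case $Uh(W-U-W_*)\le Uh(Y)\le\bar g$ for large $s$. The truncation is therefore inactive, and $(U,V)$ solves (2.1) with the function $h(\cdot-W_*)$ on some interval $(t_2,0)$.

We take the values at a time in this interval as initial data. They are smooth and non-negative. Since $Y(X,t)=\xi+o(1)\to\infty$, the solution blows up at $t=0$. By (4.12), it does so only at $x=0$.

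Finally, (3.4) and $\xi=s^{1-\alpha+o(1)}$ give $\log h(z)\le z^{1/(1-\alpha)+o(1)}$ as $z\to\infty$. Since $1/(1-\alpha)<\beta$, the stated growth bound survives the shift and the return to the original variables. ∎

## 5. Hyperbolicity condition

We first show that Assumption 1 gives the invertibility used above. We then verify the assumption.

### 5.1. Invertibility

We use the operator-valued Wiener lemma [3, 16]. It states the following for a complex Banach space $\mathcal B$ and $k\in L^1(\mathbb R;\mathcal L(\mathcal B))$. If $I-\hat k(\omega)$ is invertible for all $\omega\in\mathbb R$, then there is $k^\sharp\in L^1(\mathbb R;\mathcal L(\mathcal B))$ with $k^\sharp=k+k*k^\sharp=k+k^\sharp*k$.

**Proposition 5.1.** *Under Assumption 1, the operator $I-\mathcal T$ has a bounded inverse on $\mathcal X$.*

*Proof.* By Lemma A.2, $\mathcal T$ is convolution in $\tau$ with an integrable kernel $k$ whose values are compact operators on $\mathcal B$. So $\hat k(\omega)$ is compact. By Assumption 1, $I-\hat k(\omega)$ is injective, and hence invertible.

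The Wiener lemma shows that $I-\mathcal T$ is invertible on the space of bounded uniformly continuous functions $\mathbb R\to\mathcal B$. The operator $\mathcal T$ maps $\mathcal X$ into this space. Hence $I+(I-\mathcal T)^{-1}\mathcal T$ is the inverse on $\mathcal X$. ∎

### 5.2. Spectral analysis

**Proposition 5.2.** *There is an absolute constant $\kappa_0>0$ such that Assumption 1 holds if $0<\vartheta\kappa\le\kappa_0$.*

*Proof.* Suppose not. Then there is a sequence of parameters with $\vartheta\kappa\to0$, together with solutions $e^{\lambda\tau}\psi(y)$ of $\mathcal T\psi=\psi$, where $\lambda\in i\mathbb R$ and $\|\psi\|_{\mathcal B}=1$. We omit the index of the sequence and put $z=\sqrt\lambda$ with $\operatorname{Re}z\ge0$.

Denote the amplitudes of $\phi_\psi,\rho_\psi,W_\psi$ by $\phi,\rho,W$. They satisfy $|\phi|\le Cb$ and $|\rho|\le Cw$ with an absolute constant, and
$$
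\psi=W-\phi,\qquad \phi''-\lambda\phi=\rho=(A-F)\phi+FW,\qquad W=\vartheta(\hat K*\rho-\kappa\phi).
$$
Here
$$
\hat K(y)=\frac{\kappa|y|}{2}\cdot\frac1{1-\sqrt\gamma}\int_{\sqrt\gamma}^1e^{-qz|y|}\,dq
$$
is the Laplace transform of $K$. In particular $|W|\le C\vartheta\kappa\langle y\rangle$, and so $\|\phi\|_{\mathcal B}\to1$.

*The limit profile.* The kernel $e^{\sigma L}F$ is integrable and independent of the parameters. By the Riemann–Lebesgue lemma, $\lambda$ stays bounded. Along a subsequence, $\lambda\to\lambda_\infty$, and $\phi$ converges in $C^1_{\rm loc}$ and in $\mathcal B$ to a non-zero solution of
$$
\phi_\infty''=(\lambda_\infty+A-F)\phi_\infty,\qquad |\phi_\infty|\le Cb .
$$
Suppose that $\lambda_\infty\ne0$. Then $\phi_\infty''-\lambda_\infty\phi_\infty=O(w)$ forces exponential decay of $\phi_\infty$. This is impossible, because a self-adjoint operator has no non-real eigenvalues. Hence $\lambda_\infty=0$.

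The function $P'$ solves the same equation and also decays at $-\infty$. After multiplying by a constant, we may assume $\phi\to P'$. Then $\rho\to P'''$, with $|\rho|\le Cw$. By dominated convergence,
$$
\frac{W}{\vartheta\kappa}\to\frac12\int|y-y'|\,P'''(y')\,dy'-P'(y)=-\frac12 .
$$

*The solvability condition.* Integrate $(P'\phi'-P''\phi)'=P'(\lambda\phi+FW)$ over $\mathbb R$. The boundary terms vanish. For $\lambda\ne0$ this holds because $\phi$ decays exponentially. For $\lambda=0$ it holds because $\phi$ is bounded and $\phi''$ is integrable. Since $\int FP'=\frac12$, we obtain
$$
\lambda\int_{\mathbb R}P'\phi\,dy=\vartheta\kappa\big(\tfrac14+o(1)\big). \tag{5.1}
$$
In particular $\lambda\ne0$ far out in the sequence.

Now test $\phi''-\lambda\phi=\rho$ on $(0,\infty)$ with $1-e^{-zy}$. This gives
$$
\lambda\int_0^\infty\phi\,dy=z\phi(0)+\int_0^\infty(e^{-zy}-1)\rho\,dy
=z\Big(P'(0)-\int_0^\infty yP'''\,dy+o(1)\Big)=z\,(1+o(1)).
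$$
Since $P'-\mathbf 1_{y>0}$ is integrable, the left side of (5.1) differs from this by $O(\lambda)$. Therefore
$$
z\,(1+o(1))=\vartheta\kappa\big(\tfrac14+o(1)\big),
$$
and $\arg z\to0$. This contradicts $\arg z=\pm\pi/4$. ∎

*Proof of Theorem 2.2.* Condition (2.4) says that $0<\vartheta\kappa\le\kappa_0$. Apply Proposition 5.2 and Theorem 2.1. For part 2, use $\sqrt q-1\le q/4$. ∎

## 6. Model examples

### 6.1. Martin's system

Let $1<d_2/d_1\le(1+\kappa_0)^2$ and $f=uh(v)$, with $h$ from Theorem 2.2. Extending the solution as a constant in further variables gives blow-up in a box of any dimension. Even reflection at $x=\pm1$ gives a periodic solution, and hence blow-up for the Cauchy problem on $\mathbb R^n$ with smooth bounded data.

The condition $d_1\ge d_2$ in [11] therefore cannot be relaxed to $d_1\ge(1-\epsilon)d_2$ for any $\epsilon>0$. For $f=uh(v)$ and larger ratios $d_2/d_1$, Theorem 2.1 reduces the question to Assumption 1, which we have not verified in that range.

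### 6.2. Rates bounded by $Cue^{v^2}$

Condition (1.2) admits $\beta=2$ exactly when $d_2<2d_1$. If $d_2>2d_1$, part 2 of Theorem 2.2 applies with $\beta=2$. It gives a smooth rate $f$, increasing in $v$ and satisfying $0\le f\le Cue^{v^2}$, for which (1.1) blows up. The critical diffusion ratio for this growth class is thus $2$.

## Appendix A. Parabolic theory

We use the comparison principle and the standard regularity theory of linear parabolic equations with bounded coefficients. The two lemmas below concern the layer operator $L=\partial_y^2-A$.

**Lemma A.1.** *The function $b=\int_0^\infty e^{\sigma L}w\,d\sigma$ solves $-b''+Ab=w$. It satisfies*
$$
0<b\le C\min\{1,e^{y/2}\},\qquad |b'|+|b''|+Ab\le Cw,\qquad b(+\infty)>0 .
$$
*Moreover, $e^{\sigma L}b\to0$ pointwise as $\sigma\to\infty$.*

*Proof.* The equation $Lf=0$ has the solutions $P$ and $P^*=P\int_y^\infty P^{-2}$. We have $P^*(+\infty)=1$ and $P^*\asymp e^{-y/\sqrt2}$ for $y\le0$. In particular, there is no bounded non-zero solution.

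The function
$$
b_1=P^*\int_{-\infty}^yPw+P\int_y^\infty P^*w
$$
solves $-Lb_1=w$. It satisfies the stated bounds, by the asymptotics of $P$ and $P^*$ and by the equation. By comparison, $b\le b_1$. Thus $b_1-b$ is a bounded solution of $Lf=0$, and $b=b_1$. Finally, $e^{\sigma L}b=\int_\sigma^\infty e^{\sigma'L}w\,d\sigma'\to0$. ∎

**Lemma A.2.** *The maps $\psi\mapsto\phi_\psi$, $\psi\mapsto W_\psi$ and $\mathcal T$ are convolutions in $\tau$ with kernels in $L^1(\mathbb R;\mathcal L(\mathcal B))$ whose values are compact operators. Furthermore, $|\phi_\psi|\le C\|\psi\|_{\mathcal X}\,b$ and $|\rho_\psi|\le C\|\psi\|_{\mathcal X}\,w$.*

*Proof.* Let $S(\sigma)=e^{\sigma L}F$ and $\mathcal B_1=L^1(\mathbb R,\langle y\rangle^2dy)$. For $\|\psi\|_{\mathcal B}\le1$ we have $|S(\sigma)\psi|\le Ce^{\sigma L}w$. This gives the pointwise bounds, and also
$$
\int_0^\infty\|AS(\sigma)\|_{\mathcal B\to\mathcal B_1}\,d\sigma\le C\int\langle y\rangle^2Ab\,dy<\infty .
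$$
On non-negative functions, $e^L$ is dominated by the heat semigroup at time $1$. Hence, for $\sigma\ge1$,
$$
\|S(\sigma)\|_{\mathcal B\to\mathcal B}\le C\int\langle y\rangle^{-2}e^{(\sigma-1)L}w\,dy .
$$
The right side is integrable in $\sigma$ because $b$ is bounded. For $\sigma\le1$ the norm is bounded.

By (4.10), spatial convolution with $K(\cdot,\sigma)$ maps $\mathcal B_1$ to $\mathcal B$ with integrable norm. All these operator families are norm continuous for $\sigma>0$. The kernels of $\phi_\psi$ and $W_\psi$ are
$$
-S\qquad\text{and}\qquad\vartheta\big(KF-K*(AS)+\kappa S\big),
$$
so they are integrable.

For fixed $\sigma>0$, the operators $S(\sigma)$ and $K(\sigma)$ map bounded sets to uniformly bounded, uniformly Lipschitz families. Such families are relatively compact in $\mathcal B$. ∎
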